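\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,bm}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bl}{\bm{\lambda}}
\newcommand{\bmu}{\bm{\mu}}
\newcommand{\bR}{\bm{R}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\tG}{\widetilde G}
\newcommand{\cS}{\mathcal{S}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\title{A Schensted theorem for LLT polynomials via periodic lattice paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Cauchy identity for LLT polynomials defines a probability measure on $k$-tuples of partitions, which interact through a parameter $t$. We prove, for every $k$ and $t$, that the longest row has the law of an explicit last passage statistic of a block Toeplitz matrix built from $k$ independent random matrices. This extends Schensted's theorem, as an identity in law, to ribbon tableaux weighted by spin. We use it to find the edge behavior of the ribbon Plancherel measure of size $N$. In a window of width $N^{-1/6}$ around $t=1$ the limit is a one-parameter deformation of the maximum of $k$ independent Tracy--Widom variables, obtained by composing one Airy sheet with itself. For fixed $t\neq1$ it is a single Tracy--Widom variable. An exact distributional identity for the Airy sheet follows.
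\end{abstract}

\section{Introduction}
Lascoux, Leclerc and Thibon \cite{LLT} introduced their polynomials by counting ribbon tableaux according to spin. An LLT polynomial is indexed by a $k$-tuple of partitions, and at $t=1$ it is a product of $k$ Schur polynomials. Much of the Schur theory survives the deformation. There is a Cauchy identity \cite{Lam}, and there are insertion algorithms which prove it \cite{SW2,vL}. One basic piece has been missing: Schensted's theorem, which reads the first row from a longest increasing subsequence and so connects Schur polynomials with last passage percolation. For $k=2$ domino insertion supplies it \cite{SW1}. For $k\ge3$ and general $t$ we know of no such formula.

LLT polynomials are also partition functions of a vertex model with $k$ colors of interacting paths \cite{ABW,CGKM}. Keating \cite{Kea} showed that for certain boundary conditions, nested rectangles among them, two colors can be exchanged at a fixed cost. The same model gives the measures studied in \cite{ABW2,CGK,KN}. For the coupled domino tilings of \cite{CGK}, Keating and Nicoletti \cite{KN} predicted that the edge is governed by a one-parameter deformation of $k$ independent Airy processes.

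We take $k$ equal rectangles as the boundary condition and remove the interaction altogether. Let $G_{\bl}(X;q)$ be the LLT polynomial of $\bl=(\lambda^{(1)},\ldots,\lambda^{(k)})$ in its spin normalization, let $t=q^2$, and call $W(\bl)=\max_c\lambda^{(c)}_1$ the {\em width} of $\bl$. Given $a\times b$ matrices $A_0,\ldots,A_{k-1}$ with nonnegative integer entries, form
\[
M_j=\begin{pmatrix}A_0&&&\\A_1&A_0&&\\ \vdots&\ddots&\ddots&\\A_{j-1}&\cdots&A_1&A_0\end{pmatrix},\qquad 1\le j\le k,
\]
with zeros above the diagonal blocks. Let $L_j$ be the largest sum of entries of $M_j$ along a path with down and right steps. Our main theorem is the following.

\begin{thm}\label{thm:main}
For $X=(x_1,\ldots,x_a)$, $Y=(y_1,\ldots,y_b)$ and every integer $m\ge0$,
\[
\sum_{W(\bl)\le m}G_{\bl}(X;q)\,G_{\bl}(Y;q)=\sum_{\substack{A_0,\ldots,A_{k-1}\\ L_1\le m,\ L_2\le 2m,\ \ldots,\ L_k\le km}}\ \prod_{h,i,j}(t^hx_iy_j)^{A_h(i,j)}.
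\]
Thus, under the measure proportional to $G_{\bl}(X;q)G_{\bl}(Y;q)$, the width has the law of $\max_{j\le k}\lceil L_j/j\rceil$, where the $A_h(i,j)$ are independent geometric variables with parameters $t^hx_iy_j$.
\end{thm}

We apply this to random ribbon tableaux. Write $[k]_t=1+t+\cdots+t^{k-1}$, and let $f^{\bl}(q)$ count the standard tableaux of shape $\bl$ by spin. The {\em ribbon Plancherel measure} on tuples with $N$ cells is
\[
\PP_{N,t}(\bl)=\frac{f^{\bl}(q)^2}{N!\,[k]_t^N}.
\]
Let $F_2$ be the GUE Tracy--Widom distribution function and let $\cS$ be the Airy sheet \cite{DOV}, normalized so that $\cS(x,y)+(x-y)^2$ has law $F_2$. For real $\kappa$ define
\begin{equation}\label{eq:chi}
\chi_{k,\kappa}=\max_{1\le j\le k}\ \frac1j\max_{\substack{x_1,\ldots,x_{j-1}\ge0\\x_0=x_j=0}}\ \sum_{r=1}^j\bigl(\cS(x_{r-1},x_r)-2\kappa x_r\bigr).
\end{equation}
The same sheet appears in every term.

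\begin{thm}\label{thm:edge}
Fix $k\ge2$. Let $t=t_N>0$ be bounded, let $\bl$ have law $\PP_{N,t}$, and put $n=\sqrt{N/[k]_t}$. The following limits hold in distribution as $N\to\infty$.
\begin{enumerate}
\item[(i)] If $n^{1/3}\log t\to-\kappa\in\mathbb R$, then $n^{-1/3}(W-2n)\to\chi_{k,\kappa}$.
\item[(ii)] If $n^{1/3}\log t\to-\infty$, for instance if $t<1$ is fixed, then $n^{-1/3}(W-2n)\to F_2$.
\item[(iii)] If $t>1$ is fixed and $\nu=\sqrt{N[k]_{1/t}}$, then $\nu^{-1/3}(kW-2\nu)\to F_2$.
\end{enumerate}
Moreover, $\chi_{k,0}$ has distribution function $F_2^k$.
\end{thm}

Part (i) exhibits a deformation of the kind predicted in \cite{KN}, for the outermost particle of the Plancherel model. The last assertion is an exact formula for a functional of the Airy sheet. Conjugation exchanges $\PP_{N,t}$ and $\PP_{N,1/t}$, so the theorem describes the longest column as well.

Several known results lie close to ours. At $t=1$ the limit $F_2^k$ was found by Borodin \cite{Bor}, and for $k=2$ it also occurs for the signed permutations of Baik and Rains \cite{BR}. That LLT polynomials of rectangles are affine Demazure characters follows from \cite{GH} and \cite{Shi}; we give a direct proof of the case we need. Our path inequalities for the string cone are of the type found by Gleizer and Postnikov \cite{GP} and, in affine type $A$, by Nakashima and Zelevinsky \cite{NZ} and Kanakubo \cite{Kan}. For $a=b=1$ the inequalities $L_j\le jm$ describe the Chari--Venkatesh basis of a fusion product \cite{CV}. Demazure characters were related to last passage percolation in \cite{AGL}, and percolation on a cylinder to $q$-Whittaker measures in \cite{IMS}.

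The paper is arranged as follows. In Section \ref{sect:LLT} we recall the LLT polynomials and write the left side of Theorem \ref{thm:main} as a single partition function. In Section \ref{sect:recursion} we find a recursion in $k$ for this partition function. In Section \ref{sect:cylinder} we solve the recursion in terms of paths on a cylinder and prove Theorem \ref{thm:main}. In Section \ref{sect:edge} we prove Theorem \ref{thm:edge}.

\section{LLT polynomials}\label{sect:LLT}
In this section we describe LLT polynomials in terms of beads, and we reduce the bounded Cauchy sum to a tuple of rectangles.

Encode $\bl$ by placing a bead at each of the integers $k(\lambda^{(c)}_i-i)+c$, for $1\le c\le k$ and $i\ge1$. We say that the position $kp+c$ has {\em site} $p$ and {\em color} $c$. The beads form the Maya diagram of the partition with empty $k$-core and $k$-quotient $\bl$. Adding a cell to $\bl$ moves one bead $k$ places to the right. The {\em spin} of the move is the number of beads it jumps over.

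Let $T$ be a tuple of semi-standard tableaux of shape $\bl/\bmu$. Add its cells in increasing order of their entries, moving the beads for equal entries from left to right, and let $\mathrm{spin}(T)$ be the total spin. Then
\[
G_{\bl/\bmu}(X;q)=\sum_Tq^{\mathrm{spin}(T)}x^T.
\]
This is the ribbon function of \cite{LLT,Lam}. It is a power of $q$ times the coinversion polynomial $\mathcal L_{\bl/\bmu}(X;t)$ used in \cite{CGKM,Kea}. Define $\tG_{\bl/\bmu}$ in the same way from tableaux whose rows are strict and whose columns are weak, moving the beads for equal entries from right to left. One variable of $\tG$ moves a set of beads by $k$ simultaneously. The spin is then the number of pairs, consisting of a moved and an unmoved bead, whose order is reversed.

We use two standard facts. First, $G_{\bl/\bmu}$ is symmetric and $\omega G_{\bl/\bmu}=\tG_{\bl/\bmu}$, where $\omega$ exchanges the complete and elementary symmetric functions \cite{LT,Lam}. Second, let $\bl'$ be obtained by conjugating every component and reversing their order. Reflecting the line and exchanging beads with holes gives
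\begin{equation}\label{eq:conj}
G_{\bl/\bmu}(X;q)=\tG_{\bl'/\bmu'}(q^{k-1}X;q^{-1}).
\end{equation}

Write $\bR_{b,m}$ for the tuple of $k$ rectangles with $b$ rows of length $m$, and put $Y^{-1}=(y_1^{-1},\ldots,y_b^{-1})$. A skew function is zero if the containment it requires fails.

\begin{lem}\label{lem:complement}
If every component of $\bmu$ has at most $m$ rows, then
\[
\tG_{\bmu}(Y;q)=(y_1\cdots y_b)^{km}\,\tG_{\bR_{m,b}/\bmu}(Y^{-1};q).
\]
\end{lem}
\begin{proof}
Only the $km$ rightmost beads play a role. A tableau for the left side is a sequence $B_0,\ldots,B_b$ of configurations of these beads. Translate $B_s$ by $k(b-s)$ and read the sequence backward. It now leads from $\bmu$ to $\bR_{m,b}$. At each step exactly the beads that had stayed in place move, and the same pairs are reversed. This operation is invertible.
\end{proof}

\begin{prop}\label{prop:rectangle}
We have
\[
\sum_{W(\bl)\le m}G_{\bl}(X;q)G_{\bl}(Y;q)=\prod_{j=1}^b(q^{k-1}y_j)^{km}\cdot G_{\bR_{b,m}}(X,t^{1-k}Y^{-1};q).
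\]
\end{prop}
\begin{proof}
Let $W(\bl)\le m$. Apply \eqref{eq:conj}, then Lemma \ref{lem:complement} with $\bmu=\bl'$, then \eqref{eq:conj} again. We get
\[
G_{\bl}(Y;q)=\prod_j(q^{k-1}y_j)^{km}\cdot G_{\bR_{b,m}/\bl}(t^{1-k}Y^{-1};q).
\]
Multiply by $G_{\bl}(X;q)$ and sum over $\bl$.
\end{proof}

\section{Calculating the partition function}\label{sect:recursion}
In this section we express $G_{\bR_{b,m}}$ as a constant term and deduce a recursion in the number of colors. The tools come from the $q$-wedge spaces of \cite{KMS,LT} and from polynomial solutions of the quantum Knizhnik--Zamolodchikov equation \cite{DZ}. The identities we want are polynomial in $q$, so we take $q\in(0,1)$ generic.

Put $r=kb$. Cut the variables $z_1,\ldots,z_r$ into $k$ consecutive groups of size $b$, and write $i\sim j$ if $z_i$ and $z_j$ are in the same group. For a Laurent polynomial $g$, let $\langle g\rangle$ be the average of $gK$ over the unit torus, where
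\[
K=\prod_{i<j}\frac{1-z_i/z_j}{1-tz_i/z_j}.
\]
Let $s_i$ exchange $z_i$ and $z_{i+1}$. Call $g$ {\em $i$-null} if it is $z_{i+1}-tz_i$ times an $s_i$-invariant Laurent polynomial. In that case $gK$ is antisymmetric under $s_i$, so $\langle g\rangle=0$.

The Demazure--Lusztig operators
\[
T_ig=qg-q^{-1}(z_{i+1}-tz_i)\frac{g-s_ig}{z_{i+1}-z_i}
\]
satisfy the braid relations. The operator $T_i$ commutes with multiplication by $s_i$-invariants, and
\begin{equation}\label{eq:T}
T_i1=q,\qquad T_iz_i=q^{-1}z_{i+1}.
\end{equation}
Every Laurent polynomial is the sum of an $s_i$-invariant one and an $i$-null one. These form the eigenspaces of $T_i$ for $q$ and $-q^{-1}$. They are orthogonal for the pairing $\langle gg'\rangle$, so $T_i$ is self-adjoint. Note also that $T_i$ preserves the total degree, and any upper or lower bound imposed on all the exponents.

Let $\bc^0=(k^b,\ldots,1^b)$. For a rearrangement $\bc$ of $\bc^0$, let $w$ be the shortest permutation with $\bc=w\bc^0$, and define
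\[
\psi_{\bc^0}=\prod_{i<j,\ i\sim j}(z_i^{-1}-tz_j^{-1}),\qquad \psi_{\bc}=T_w\psi_{\bc^0}.
\]
If $c_i>c_{i+1}$, then $\psi_{s_i\bc}=T_i\psi_{\bc}$. If $c_i=c_{i+1}$, then $T_iT_w=T_wT_j$ for some $j$ with $j\sim j+1$. Since $\psi_{\bc^0}$ is $j$-null, $\psi_{\bc}$ is then $i$-null.

Consider a sequence $B$ of $r$ positions with sites $p_1,\ldots,p_r$ and colors $\bc$. For a symmetric Laurent polynomial $f$ put
\[
\Psi_f(B)=\langle f\,z_1^{p_1}\cdots z_r^{p_r}\,\psi_{\bc}\rangle.
\]
We identify a configuration of $r$ beads with its decreasing sequence of positions.

\begin{lem}\label{lem:pieri}
For a configuration $B$ we have $\Psi_{e_sf}(B)=\sum_{B'}q^{\mathrm{spin}}\Psi_f(B')$, where the sum is over the configurations $B'$ obtained by moving $s$ beads of $B$ by $k$ simultaneously.
\end{lem}
\begin{proof}
If two adjacent entries of a sequence are equal, then $\Psi_f$ vanishes, because the polynomial being averaged is null. We claim that
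\[
\Psi_f(\ldots,u,u',\ldots)=q\,\Psi_f(\ldots,u',u,\ldots)\qquad\text{if }0<u'-u<k.
\]
Either $u,u'$ have the same site and $u$ has the smaller color, or they have consecutive sites and $u$ has the larger color. By self-adjointness, the two cases are the two identities in \eqref{eq:T}.

Multiplying $f$ by $e_s$ adds $k$ to $s$ of the entries in all possible ways. Sort each resulting sequence by adjacent swaps. A pair that is out of order consists of an unmoved and a moved bead at distance less than $k$, so each swap contributes $q$. Sequences with a repeated entry contribute zero.
\end{proof}

Let $B_0$ be the configuration in which every color occupies the sites $0,\ldots,b-1$. Define
\[
\mathcal I_b[f]=\frac1{b!^k}\int f\prod_{i\ne j,\ i\sim j}(1-z_i/z_j)\prod_{i<j,\ i\not\sim j}\frac{1-z_i/z_j}{1-tz_i/z_j},
\]
where the integral is the average over the torus. The first product is homogeneous of degree zero in each group. Hence only the constant term of the second product contributes to $\mathcal I_b[1]$, and $\mathcal I_b[1]=1$.

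\begin{lem}\label{lem:vacuum}
We have $\Psi_1(B)=0$ for every configuration $B\ne B_0$. Moreover $\Psi_f(B_0)=C\,\mathcal I_b[f]$, where $C\neq0$ does not depend on $f$.
\end{lem}
\begin{proof}
Each $\psi_{\bc}$ is a homogeneous polynomial in the $z_i^{-1}$, of total degree $k\binom b2$ and of degree at most $b-1$ in each. The expansion of $K$ has degree zero and contains no negative power of $z_1$. So $\Psi_1(B)\ne0$ requires $\sum p_i=k\binom b2$ and $p_1\le b-1$. The $b$ sites of each color are distinct and at most $p_1$, which forces $B=B_0$.

Let $z^p$ be the monomial of $B_0$ and let $w\bc^0$ be its sequence of colors. By self-adjointness, $\Psi_f(B_0)=\langle f\psi_{\bc^0}g\rangle$ with $g=T_{w^{-1}}z^p$. The product
\[
K\psi_{\bc^0}=\prod_{i<j,\ i\sim j}(z_i^{-1}-z_j^{-1})\prod_{i<j,\ i\not\sim j}\frac{1-z_i/z_j}{1-tz_i/z_j}
\]
is antisymmetric in each group, so we may antisymmetrize $g$ in each group. As $g$ is a polynomial of total degree $k\binom b2$, the result is a constant times $\prod_{i<j,\,i\sim j}(z_i-z_j)$. This gives the formula, with $C$ a Laurent polynomial in $q$. At $q=1$ we have $T_i=s_i$, and $g$ has exponents $b-1,\ldots,0$ in every group. So $C$ is not identically zero.
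\end{proof}

\begin{prop}\label{prop:recursion}
Let $V=(v_1,\ldots,v_n)$ with $n\ge b$, and let $F_k(V)=G_{\bR_{b,m}}(V;q)$ be the polynomial for $k$ colors. Then $F_0=1$ and
\begin{equation}\label{eq:recursion}
F_k(V)=\sum_{S\subseteq\{1,\ldots,n\},\ |S|=b}\ \frac{\prod_{i\in S}v_i^m}{\prod_{i\in S,\,j\notin S}(1-v_j/v_i)}\,F_{k-1}(tv_S,v_{S^c}).
\end{equation}
\end{prop}
\begin{proof}
Take $f=\prod_{i,j}(1+v_jz_i)$. By Lemmas \ref{lem:pieri} and \ref{lem:vacuum}, the value of $\Psi_f$ on the translate $B_0-km$ is $C\,\tG_{\bR_{b,m}}(V;q)$. It is also the value on $B_0$ of $\Psi_{f(z_1\cdots z_r)^{-m}}$. Hence
\begin{equation}\label{eq:CT}
\tG_{\bR_{b,m}}(V;q)=\mathcal I_b\Bigl[\prod_iz_i^{-m}\prod_{i,j}(1+v_jz_i)\Bigr].
\end{equation}
Applying $\omega$ gives $F_k(V)=\mathcal I_b[\prod_iz_i^{-m}\prod_{i,j}(1-v_jz_i)^{-1}]$ for $|v_j|<1$.

Put $\zeta_i=1/z_i$ and integrate over the last group by residues. Inside the unit circle the only poles are at the $v_j$. The Vandermonde factor forces the $b$ variables to take distinct values $v_S$, and the residue produces the fraction in \eqref{eq:recursion}. Each remaining variable is multiplied by $\prod_{j\in S}(1-v_j/\zeta_i)/(1-tv_j/\zeta_i)$. This replaces $v_j$ by $tv_j$ for $j\in S$.
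\end{proof}

The operator in \eqref{eq:recursion} is the one studied in \cite{SZ,DK}.

\section{Paths on the cylinder}\label{sect:cylinder}
In this section we identify $F_k$ with a Demazure character of $\widehat{\mathfrak{sl}}_n$, where $n=a+b$, and we describe its string polytope by the inequalities $L_j\le jm$. Setting variables to zero, it is enough to treat $a,b\ge2$.

We first state the result from crystal theory that we use. Let $(c_{de})$ be a symmetric generalized Cartan matrix. Let $d_1,d_2,\ldots$ be a sequence of indices in which each index occurs infinitely often and consecutive terms differ. For a finitely supported integer sequence $\pi$ put
\[
\sigma_r=\pi_r+\sum_{s>r}c_{d_rd_s}\pi_s.
\]
Among the $r$ with $d_r=d$, consider those that maximize $\sigma_r$. The operator $f_d$ adds $1$ to $\pi_r$ at the first of them. If the maximum is positive, $e_d$ subtracts $1$ at the last of them, and then $f_de_d\pi=\pi$. Let $\mathcal B$ be the set generated from $0$ by the $f_d$. This is Kashiwara's realization of $B(\infty)$ in the coordinates of \cite{NZ}, and it is also the set of string parameters of $B(\infty)$. Write $\partial_d=(1-e^{-\alpha_d})^{-1}(1-e^{-\alpha_d}s_d)$ for the Demazure operators.

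\begin{thm}[Kashiwara \cite{Kas}, Littelmann \cite{Lit}]\label{thm:demazure}
If $s_{d_1}\cdots s_{d_R}$ is reduced and $\Lambda$ is a dominant weight, then
\[
\partial_{d_1}\cdots\partial_{d_R}e^\Lambda=\sum_\pi e^{\Lambda-\sum_r\pi_r\alpha_{d_r}}.
\]
The sum is over the $\pi\in\mathcal B$ with $\pi_r=0$ for $r>R$ and $\sigma_r\le\langle\Lambda,\alpha_{d_r}^\vee\rangle$ for $r\le R$.
\end{thm}

Use matrix coordinates $(i,j)$ for the cells of $\Z^2$, and cut the plane into $a\times b$ blocks. Give each cell a {\em level} and a {\em residue},
\[
h(i,j)=\lceil i/a\rceil-\lceil j/b\rceil,\qquad d(i,j)=i+j-b-1\pmod n.
\]
Both are invariant under translation by $(a,b)$. We call the quotient by this translation the {\em cylinder}. A tuple $A=(A_0,\ldots,A_{k-1})$ is a function on the cells of the cylinder with levels $0,\ldots,k-1$, and $M_j$ is a window of its periodic extension.

List the cells of level at most $k-1$ on the cylinder by reading the rows $i=ka,ka-1,\ldots$, each from column $1$ to column $b$. Their residues form our sequence $d_1,d_2,\ldots$, for the Cartan matrix of $\widehat{\mathfrak{sl}}_n$. Every cell comes before its upper and right neighbors. Two occurrences of a letter $d$ are therefore separated by both $d-1$ and $d+1$. No braid move or cancellation can ever apply, so every initial segment is reduced. We take $R=kab$, which selects the levels $0,\ldots,k-1$, and $\Lambda=m\Lambda_0$.

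Regard $\pi$ and $\sigma$ as periodic functions on the plane. With $\epsilon=(-1,1)$ we have
\begin{equation}\label{eq:sigma}
\sigma(u)=\pi(u)+2\sum_{s\ge1}\pi(u+s\epsilon)-\sum_{s\ge0}\bigl(\pi(u+(-1,0)+s\epsilon)+\pi(u+(0,1)+s\epsilon)\bigr).
\end{equation}
Call a path with down and right steps {\em admissible} if it begins with an infinite ray in some column $j$ and ends with an infinite ray in some row $i$, where $h(i,j)\le k-1$. An {\em outer corner} is entered by a down step and left by a right step. An {\em inner corner} is the opposite. The path whose only corner is $u$ is the {\em hook} of $u$. For an admissible path $\Gamma$ let $\Phi_\Gamma(\pi)=\sum_{u\in\Gamma}\sigma(u)$.

\begin{lem}\label{lem:corners}
We have $\Phi_\Gamma(\pi)=\sum_{u\ \mathrm{outer}}\pi(u)-\sum_{u\ \mathrm{inner}}\pi(u)$.
\end{lem}
\begin{proof}
Fix a cell $u'$ of the plane, and let $u$ be the cell of $\Gamma$ on the same antidiagonal. By \eqref{eq:sigma}, $\pi(u')$ can only be contributed by $u$ and its two neighbors on $\Gamma$. If $u'$ is above $u$, the total coefficient is $2-1-1=0$. If $u'$ is below $u$, there is no contribution. If $u'=u$, the coefficient is $1$ minus the number of those neighbors that lie to the left of or below $u$.
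\end{proof}

\begin{lem}\label{lem:cone}
The set $\mathcal B$ consists of the $\pi$ with $\Phi_\Gamma(\pi)\ge0$ for all admissible $\Gamma$.
\end{lem}
\begin{proof}
Let $\mathcal K$ be the set defined by these inequalities, and let $\pi\in\mathcal K$. Suppose that $f_d$ acts at the cell $u$ of the cylinder, and that $\Gamma$ has $s\geq1$ inner corners at lifts of $u$. Replacing each of them by the corresponding lift of $u-\epsilon$ gives an admissible path $\Gamma'$. The cell $u-\epsilon$ has residue $d$ and precedes $u$ in our list, so $\sigma(u-\epsilon)\le\sigma(u)-1$. Therefore
\[
\Phi_\Gamma(\pi)\ge\Phi_{\Gamma'}(\pi)+s\ge s.
\]
By Lemma \ref{lem:corners}, $\Phi_\Gamma(f_d\pi)\ge\Phi_\Gamma(\pi)-s\ge0$. If $\Gamma$ has no such corners, $\Phi_\Gamma$ does not decrease. So $\mathcal K$ is stable under $f_d$, and $\mathcal B\subseteq\mathcal K$.

The same argument, with outer corners and $u+\epsilon$, shows that $\mathcal K$ is stable under $e_d$ whenever $e_d$ is defined. The hooks show that $\pi\ge0$. If $\pi\neq0$, then $\sigma=\pi>0$ at its last nonzero cell, so some $e_d$ is defined. Induction on $\sum_r\pi_r$ gives $\pi=f_de_d\pi\in\mathcal B$.
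\end{proof}

Now let $\pi$ be supported on the levels $0,\ldots,k-1$, so that $\sigma=0$ on negative levels. On the levels $0,\ldots,k-1$ define
\[
A(u)=m\,\mathbf 1[d(u)=0]-\sigma(u).
\]
This change of variables is triangular with diagonal entries $-1$, so it is a bijection on integer arrays. The conditions on $\sigma$ in Theorem \ref{thm:demazure} become $A\ge0$.

\begin{lem}\label{lem:polytope}
Suppose $A\ge0$. Then $\pi\in\mathcal B$ if and only if $L_j\le jm$ for $j=1,\ldots,k$. Moreover, $\pi(u)$ is $m(h(u)+1)$ minus the sum of $A$ over the cells of nonnegative level in the hook of $u$.
\end{lem}
\begin{proof}
Consider a maximal segment of an admissible path lying in nonnegative levels. It enters through the top of a diagonal block and leaves through the right side of a diagonal block. Suppose these span $j$ diagonal blocks. Then $j\le k$ by admissibility, and the segment lies in a translate of $M_j$. The antidiagonals of residue $0$ are those through the top right cells of the diagonal blocks, so the segment meets exactly $j$ of them. Its contribution to $\Phi_\Gamma$ is $jm$ minus the sum of $A$ along it. Hence the inequalities $L_j\le jm$ imply $\Phi_\Gamma\ge0$. Applied to a hook, the same count gives the formula for $\pi(u)$.

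Conversely, $L_j$ is attained by a path between the corners of $M_j$ that stays in nonnegative levels. Adding two rays gives an admissible path with $\Phi_\Gamma=jm-L_j$. We conclude by Lemma \ref{lem:cone}.
\end{proof}

It remains to calculate the character. Take variables $v_i$, $i\in\Z$, with $v_{i+n}=tv_i$, and set $e^{-\alpha_d}=v_{d+1}/v_d$. The reflection $s_d$ exchanges $v_i$ and $v_{i+1}$ for all $i\equiv d$. Define $E_i$ for $i\in\Z$ by $E_0=e^{m\Lambda_0}$ and $E_i=E_{i-1}v_i^m$. Then $E_i$ is fixed by $s_d$ unless $d\equiv i$. We write $\doteq$ for equality up to a monomial in $t$ and $v_1\cdots v_n$, both of which are fixed by every $s_d$.

\begin{lem}\label{lem:character}
We have $\partial_{d_1}\cdots\partial_{d_R}E_0\doteq E_{ka}\,F_k(v_{ka-n+1},\ldots,v_{ka})$.
\end{lem}
\begin{proof}
Suppose that the operators of the levels $0,\ldots,h-1$ produce $E_{ha}F_h(v_{ha-n+1},\ldots,v_{ha})$, as they do for $h=0$. The letters of level $h$ generate the symmetric group of the $n$ variables
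\[
V'=(v_{ha-b+1},\ldots,v_{ha+a}).
\]
Let $S$ index the first $b$ of these variables. Since $v_{i-n}=t^{-1}v_i$ and $F_h$ is symmetric and homogeneous,
\[
E_{ha}F_h(v_{ha-n+1},\ldots,v_{ha})\doteq E_{ha-b}\prod_{i\in S}v_i^m\cdot F_h(tv_S,v_{S^c}).
\]
The factor $E_{ha-b}\doteq E_{ha+a}$ is fixed by this symmetric group. The word of level $h$ is a reduced word for the Grassmannian permutation of the $a\times b$ rectangle. On a function that is symmetric in $v_S$ and in $v_{S^c}$, its Demazure operator divides by $\prod_{i\in S,\,j\notin S}(1-v_j/v_i)$ and sums over all choices of $S$. By Proposition \ref{prop:recursion} the result is $E_{(h+1)a}F_{h+1}(V')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:demazure} and Lemmas \ref{lem:polytope} and \ref{lem:character}, $F_k(v_{ka-n+1},\ldots,v_{ka})$ is a monomial times
\[
\sum_{A:\ L_j\le jm\text{ for all }j}\ \prod_u\beta(u)^{A(u)}.
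\]
Here $\beta(u)$ is the product of $v_{d(u')}/v_{d(u')+1}$ over the cells $u'$ of the plane, of level at most $k-1$, whose hook contains $u$. These cells run from $u$ downward and from $u$ to the left. For the entry $A_h(i,j)$ take $u=(ha+i,j)$. The residues of the cells $u'$ are then the consecutive integers from $hn+i-kb$ to $ka+j-b-1$, so
\[
\beta(u)=\frac{v_{hn+i-kb}}{v_{ka-b+j}}=t^{h+1-k}\,\frac{v_{ka-n+i}}{v_{ka-b+j}}.
\]
Setting $(v_{ka-n+1},\ldots,v_{ka})=(X,t^{1-k}Y^{-1})$ gives $\beta(u)=t^hx_iy_j$. By Proposition \ref{prop:rectangle}, the two sides of the theorem agree up to a monomial factor. Both are polynomials in $X$ and $Y$ with constant term $1$, so they are equal. For the statement about laws, take positive parameters with all $t^hx_iy_j<1$ and divide by the limit as $m\to\infty$.
\end{proof}

\begin{example}
Let $k=3$ and $a=b=m=1$, and put $z=x_1y_1$. The conditions are
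\[
A_0\le1,\qquad 2A_0+A_1\le2,\qquad \max(3A_0+2A_1,\ 2A_0+2A_1+A_2)\le3.
\]
The solutions $A_0A_1A_2$ are $000$, $100$, $010$, $001$, $101$, $011$, $002$ and $003$. On the other side there are eight tuples whose components are empty or a single cell. Both sides equal
\[
1+(1+t+t^2)z+(t^2+t^3+t^4)z^2+t^6z^3.
\]
\end{example}

Taking $a=b=N$ and extracting the coefficient of $x_1\cdots x_Ny_1\cdots y_N$ gives the version for permutations.

\begin{cor}\label{cor:perm}
Choose a uniform $N\times N$ permutation matrix. Independently assign each of its ones to one of $A_0,\ldots,A_{k-1}$, choosing $A_h$ with probability $t^h/[k]_t$. Then $\max_j\lceil L_j/j\rceil$ has the law of $W$ under $\PP_{N,t}$.
\end{cor}

There is also a version for the dual Cauchy sum, which is the one relevant to coupled tilings \cite{KN}.

\begin{cor}
Theorem \ref{thm:main} holds with $\tG_{\bl}(Y;q)$ in place of $G_{\bl}(Y;q)$, with the following changes. The $A_h$ are $0$-$1$ matrices, so the random entries are Bernoulli with odds $t^hx_iy_j$. The quantity $L_j$ is the length of the longest sequence of ones in $M_j$ with weakly increasing rows and strictly increasing columns.
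\end{cor}
\begin{proof}
View $A$ as a periodic multiset of points. Perturb the points periodically so that those in a common row or column form an increasing sequence. This gives a permutation with levels, as in Corollary \ref{cor:perm}, and preserves each $L_j$. The tuples $A$ giving a fixed permutation contribute a power of $t$ times a product $Q_D(X)Q_{D'}(Y)$ of fundamental quasisymmetric functions. Apply to both sides of Theorem \ref{thm:main} the involution that complements $D'$. It restricts to $\omega$ on symmetric functions. The right side now counts the $0$-$1$ tuples, with points in a common column perturbed into a decreasing sequence.
\end{proof}

\begin{remark}
Lemma \ref{lem:complement} and \eqref{eq:CT} also give an analogue of Gessel's Toeplitz determinant formula \cite{Ges}. Summing over the $\bl$ whose components have at most $m$ rows, for $0<t<1$,
\[
\sum_{\bl}\frac{\xi^{2|\bl|}}{|\bl|!^2}\,f^{\bl}(q)^2=\mathcal I_m\Bigl[\exp\Bigl(\xi\sum_{i=1}^{km}(z_i+z_i^{-1})\Bigr)\Bigr].
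\]
\end{remark}

\section{Random ribbon tableaux}\label{sect:edge}
In this section we prove Theorem \ref{thm:edge}. From now on $n$ is a large real parameter. We write {\em with high probability} for probability tending to $1$, and $C,\delta$ for positive constants.

Let $A_0,\ldots,A_{k-1}$ be independent Poisson processes on $[0,n]^2$ with intensities $1,t,\ldots,t^{k-1}$. Arrange them in blocks to form $M_j\subset[0,jn]^2$, the first coordinate being the row. Let $L_j$ be the length of the longest increasing chain in $M_j$, and let $W=\max_j\lceil L_j/j\rceil$. Given that there are $N$ points in total, this is the variable of Corollary \ref{cor:perm}.

It is enough to prove the theorem in this model, with $\nu=n\sqrt{[k]_t[k]_{1/t}}$. Indeed, adding points can only increase $W$. With high probability a sample of size $N$ lies between Poisson samples of means $N\pm N^{0.6}$, and this changes $n$ and $\nu$ by $O(N^{0.1})=o(n^{1/3})$.

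Write $\ell(R)$ for the length of the longest chain in a rectangle $R$. If the points of $R$ form a Poisson process whose intensity is a product measure with a density, then the law of $\ell(R)$ depends only on the total mass $\mu$. We use three known results.
\begin{enumerate}
\item[(P1)] As $\mu\to\infty$, $\mu^{-1/6}(\ell-2\sqrt\mu)\to F_2$ \cite{BDJ}. In particular $(1+\mu)^{-1/6}(\ell-2\sqrt\mu)$ is tight over all $\mu\ge0$.
\item[(P2)] For all $\mu,s\ge0$ we have $\PP\bigl(\ell\ge2\sqrt\mu+s(1+\mu)^{1/6}\bigr)\le Ce^{-\delta s}$. This follows from the upper tail bound in \cite{Sep}.
\item[(P3)] For unit intensity, let $R$ have corners $(sn+xn^{2/3},sn-xn^{2/3})$ and $(s'n+yn^{2/3},s'n-yn^{2/3})$. Then $n^{-1/3}(\ell(R)-2(s'-s)n)$ converges in law to the directed landscape, uniformly on compact subsets of $\{s<s'\}$ \cite{DV}. The limit is continuous, and at $(s,s')=(0,1)$ it is $\cS(x,y)$.
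\end{enumerate}

\begin{lem}\label{lem:uniform}
Consider a random configuration in $[0,jn]^2$ whose restriction to each block is a Poisson process of constant intensity. Suppose these intensities are dominated by a product measure $\mu$ with bounded density and total mass $|\mu|$. With high probability the following hold.
\begin{enumerate}
\item[(a)] Every rectangle $R$ satisfies $\ell(R)\le2\sqrt{\mu(R)}+C(1+\mu(R))^{1/6}\log^2n$.
\item[(b)] Take an increasing curve from $(0,0)$ to $(jn,jn)$ through a longest chain. If a point of the curve cuts off fractions $\alpha$ and $\beta$ of the two marginals of $\mu$, then the length of the chain is at most
\[
2\sqrt{|\mu|}\bigl(1-\tfrac14(\alpha-\beta)^2\bigr)+Cn^{1/3}\log^2n.
\]
\end{enumerate}
\end{lem}
\begin{proof}
For rectangles inside one block, round the corners outward to a grid of mesh $n^{-2}$, and use (P2) with a union bound. A chain in a general rectangle $R$ splits into fewer than $2j$ pieces, each inside one block. They span rectangles $R_i$ whose projections on each axis do not overlap, so $\sum_i\sqrt{\mu(R_i)}\le\sqrt{\mu(R)}$ by Cauchy--Schwarz. This gives (a). For (b), apply (a) before and after the given point, and use
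\[
\sqrt{\alpha\beta}+\sqrt{(1-\alpha)(1-\beta)}\le1-\tfrac14(\alpha-\beta)^2.\qedhere
\]
\end{proof}

\subsection{The critical window}
For a rectangle with sides $u$ and $v$, put $\bar\ell(R)=\ell(R)-u-v$. For $x,y\ge0$ define
\begin{align*}
S_n(y,x)&=n^{-1/3}\,\bar\ell\bigl([2yn^{2/3},n]\times[0,n-2xn^{2/3}]\bigr)&&\text{in }A_0,\\
D_n(x,y)&=n^{-1/3}\,\bar\ell\bigl([0,2yn^{2/3}]\times[n-2xn^{2/3},n]\bigr)&&\text{in }A_1.
\end{align*}
In the notation of (P3), the first rectangle runs from position $y$ at time $yn^{-1/3}$ to position $x$ at time $1-xn^{-1/3}$. So $S_n\to\cS$ in law, uniformly on compact subsets of $[0,\infty)^2$.

\begin{lem}\label{lem:tail}
For each $C_0$ there is a tight family of random variables $K_n$ such that
\[
S_n(y,x)\le K_n-\tfrac16(x-y)^2+x+y\qquad\text{for }0\le x,y\le C_0n^{1/6}.
\]
\end{lem}
\begin{proof}
For integers $p,p'$ in this range, let $Z$ be the maximum of $S_n$ over $y\in[p,p+1]$ and $x\in[p',p'+1]$. Extend $A_0$ to a Poisson process on the plane, and put
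\[
P=(2pn^{2/3}-n,\,-n),\qquad Q=(2n,\,2n-2p'n^{2/3}).
\]
Consider the rectangles joining $P$ and $Q$ to the two corners of a maximizing rectangle. They lie outside $[0,n]^2$, and their sides are $n+O(n^{2/3})$. Condition on the process in $[0,n]^2$. By (P1), both have $\bar\ell\ge-Cn^{1/3}$ with probability at least $1/2$. In that case the rectangle from $P$ to $Q$ has $\bar\ell\ge(Z-2C)n^{1/3}$. Its sides satisfy
\[
2\sqrt{uv}-u-v=-(\sqrt u-\sqrt v)^2\le-\tfrac13(p-p')^2n^{1/3}.
\]
So (P2) gives $\PP(Z\ge s-\frac13(p-p')^2)\le Ce^{-\delta s}$. Take $s=K+p+p'$, sum over $p$ and $p'$, and use $(p-p')^2\ge\frac12(x-y)^2-1$.
\end{proof}

The same bound passes to $\cS$ on $[0,\infty)^2$. Hence the maxima in \eqref{eq:chi} are finite and attained.

\begin{proof}[Proof of Theorem \ref{thm:edge}(i)]
Fix $j\le k$. Take an increasing curve through a longest chain of $M_j$ that stays in the blocks on or below the diagonal. All intensities are at most $1+Cn^{-1/3}$. By (P1), $L_j\ge jL_1\ge2jn-n^{1/3}\log n$ with high probability. So Lemma \ref{lem:uniform}(b) keeps the curve within $Cn^{5/6}$ of the diagonal.

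The curve therefore visits every diagonal block. Between consecutive ones it cuts across a corner of a copy of $A_1$. Hence, with high probability,
\begin{equation}\label{eq:decomp}
n^{-1/3}(L_j-2jn)=\max\Bigl\{\sum_{r=1}^jS_n(y_{r-1},x_r)+\sum_{r=1}^{j-1}D_n(x_r,y_r)\Bigr\},
\end{equation}
where $y_0=x_j=0$ and the other variables range over $[0,C_0n^{1/6}]$.

Put $\kappa_n=2n^{1/3}(1-\sqrt t)$, which tends to $\kappa$. The rectangles defining $D_n$ have mass $O(n^{5/3})$, and $n^{5/18}\log^2n=o(n^{1/3})$. By Lemma \ref{lem:uniform}(a), applied to $A_1$, we have uniformly in this range
\begin{equation}\label{eq:D}
D_n(x,y)\le-2n^{1/3}(\sqrt x-\sqrt y)^2-2\kappa_n\sqrt{xy}+o(1).
\end{equation}
For large $n$ the first term is at most $-(x-y)^2$. Let $U$ be the largest of the variables in \eqref{eq:decomp}. The sequence $y_0,x_1,y_1,\ldots,x_j$ starts and ends at $0$ and reaches $U$. By Lemma \ref{lem:tail} and \eqref{eq:D}, the expression in braces is at most $jK_n+1-\delta U^2+CU$. Its maximum is at least $jS_n(0,0)$, which is tight. So at a maximizer $U$ is tight, and then \eqref{eq:D} forces $x_r-y_r\to0$ in probability.

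For a function $S$ put
\[
\mathsf L_j^U(S)=\max\Bigl\{\sum_{r=1}^j\bigl(S(x_{r-1},x_r)-2\kappa x_r\bigr):\ x_0=x_j=0,\ 0\le x_r\le U\Bigr\}.
\]
The $S_n$ converge uniformly on compact sets to a continuous limit. So \eqref{eq:decomp} is at most $\mathsf L_j^U(S_n)+o(1)$, outside an event whose probability is small when the constant $U$ is large.

For the reverse inequality, choose $y_r=x_r$ to attain $\mathsf L_j^U(S_n)$. This choice depends only on $A_0$, so it is independent of $A_1$. By (P1), $D_n(x_r,x_r)+2\kappa x_r\to0$ in probability.

Let $n\to\infty$ and then $U\to\infty$. The variables $n^{-1/3}(L_j-2jn)$ converge jointly to the inner maxima in \eqref{eq:chi}, which proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:edge}(ii) and of the last assertion]
Decreasing $t$ thins $A_1,\ldots,A_{k-1}$ and leaves $A_0$ unchanged. In case (ii), for any fixed $\kappa$ and large $n$, the width therefore lies between $L_1$ and the width for the parameter $e^{-\kappa n^{-1/3}}$. After scaling, these converge to $\cS(0,0)$ and $\chi_{k,\kappa}$. By continuity of $\cS$ and the bound of Lemma \ref{lem:tail}, $\chi_{k,\kappa}$ decreases to $\cS(0,0)$ as $\kappa\to\infty$. This proves (ii).

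At $t=1$ we have $f^{\bl}=|\bl|!\prod_cf^{\lambda^{(c)}}/|\lambda^{(c)}|!$. The Poissonized measure is thus a product of $k$ Poissonized Plancherel measures with parameter $n^2$. By (P1), $n^{-1/3}(W-2n)$ has limiting distribution function $F_2^k$. Compare this with (i) at $\kappa=0$.
\end{proof}

\subsection{Fixed $t>1$}
Here the longest chain leaves the diagonal. We compare $M_k$ with a model in which all blocks are independent.

\begin{proof}[Proof of Theorem \ref{thm:edge}(iii)]
Let $\mu$ be the product measure on $[0,kn]^2$ with density $t^{I-J}$ in the block $(I,J)$. Its mass is $\nu^2$. It equals the intensity of $M_k$ where $I\ge J$, and it dominates that intensity everywhere. By Lemma \ref{lem:uniform}(a), with high probability
\[
\frac{L_j}j\le\frac{2n}{j}\sqrt{[j]_t[j]_{1/t}}+o(n)=2n\,\frac{\sinh(j\log q)}{j\sinh(\log q)}+o(n).
\]
The main term is strictly increasing in $j$. So it suffices to show that $\nu^{-1/3}(L_k-2\nu)\to F_2$, since then $W=\lceil L_k/k\rceil$ with high probability.

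Let $\gamma$ be the curve of points that cut off equal fractions of the two marginals of $\mu$. It is $n$ times a fixed piecewise linear curve. For $0<r<k$ we have
\[
\frac{[r]_t}{[k]_t}<\frac rk<\frac{[r]_{1/t}}{[k]_{1/t}}.
\]
Hence $\gamma$ crosses row $rn$ strictly before column $rn$, and it stays at distance at least $\delta n$ from the blocks with $I<J$. Its slope in the block $(I,J)$ is proportional to $t^{I+J}$. So $\gamma$ meets each of its translates by a nonzero multiple of $(n,n)$ in finitely many points.

Around each of these points of $\gamma$, center a square {\em box} of side $n^{0.8}$. Let $\mathcal T$ be the set of points within $n^{0.7}$ of $\gamma$, and let $\mathcal T_0$ be $\mathcal T$ with the boxes removed. We intersect all of these sets with $[0,kn]^2$. For large $n$, no translate of a point of $\mathcal T_0$ by a nonzero multiple of $(n,n)$ lies in $\mathcal T$ or in a box. Indeed, a point within $n^{0.7}$ of both $\gamma$ and a translate of $\gamma$ is within $O(n^{0.7})$ of an intersection point, so it lies in a box. Also, a translate of a box can meet $\mathcal T$ only if its center is on $\gamma$, in which case it is one of the boxes.

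Let $M'$ agree with $M_k$ on $\mathcal T_0$, and be an independent Poisson process of intensity $\mu$ elsewhere. By the previous paragraph, $M'$ is a Poisson process of intensity $\mu$. Furthermore, let $(\eta,\eta^*)$ be either $(M_k,M')$ or $(M',M_k)$. Then the restriction of $\eta^*$ to any one box is a Poisson process of intensity $\mu$ that is independent of $\eta$. Write $\ell_\eta$ and $\ell_{\eta^*}$ for the lengths of the longest chains.

We claim that if $\ell_\eta\ge2\nu-2n^{1/3}\log n$ with high probability, then $\ell_{\eta^*}\ge\ell_\eta-n^{0.3}$ with high probability. Take an increasing curve through a longest chain of $\eta$, determined by $\eta$. By Lemma \ref{lem:uniform}(b) it stays within $O(n^{2/3}\log n)$ of $\gamma$, and so inside $\mathcal T$. Its part in a given box spans a rectangle $R$ contained in that box. By Lemma \ref{lem:uniform}(a), the chain has at most
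\[
2\sqrt{\mu(R)}+Cn^{0.8/3}\log^2n
\]
points in $R$. Since $R$ is determined by $\eta$, (P1) shows that with high probability $\eta^*$ has a chain in $R$ with at least $2\sqrt{\mu(R)}-n^{0.8/3}\log n$ points. Substitute these chains in the boundedly many boxes, and keep the part in $\mathcal T_0$, where $\eta$ and $\eta^*$ agree. This proves the claim.

By (P1) we have $\ell_{M'}\ge2\nu-n^{1/3}\log n$ with high probability. So the claim applies to $\eta=M'$, and its conclusion shows that it also applies to $\eta=M_k$. Therefore $|L_k-\ell_{M'}|\le n^{0.3}$ with high probability. Applying (P1) to $M'$ completes the proof.
\end{proof}

\section{Conclusion}
We have shown that the width under an LLT Cauchy measure is a last passage statistic of independent variables. The proof writes the bounded Cauchy sum as the partition function for $k$ equal rectangles and describes its string polytope by paths on a cylinder. For the ribbon Plancherel measure this gives the edge law for every fixed $t$ and throughout the critical window around $t=1$.

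Our results have three limits. Theorem \ref{thm:main} is an identity in law, and we have not constructed an insertion algorithm that realizes it. It concerns only the longest row, so the joint law of the $k$ colors and the full edge process predicted in \cite{KN} are not determined here. Finally, Theorem \ref{thm:edge} does not cover sequences with $t\to1$ and $n^{1/3}\log t\to+\infty$.

\begin{thebibliography}{99}
\bibitem{ABW} A. Aggarwal, A. Borodin, M. Wheeler, Colored fermionic vertex models and symmetric functions, arXiv:2101.01605.
\bibitem{ABW2} A. Aggarwal, A. Borodin, M. Wheeler, Coloured corner processes from asymptotics of LLT polynomials, arXiv:2309.05970.
\bibitem{AGL} O. Azenhas, T. Gobet, C. Lecouvey, Non symmetric Cauchy kernel, crystals and last passage percolation, arXiv:2212.06587.
\bibitem{BDJ} J. Baik, P. Deift, K. Johansson, On the distribution of the length of the longest increasing subsequence of random permutations, J. Amer. Math. Soc. 12 (1999).
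\bibitem{BR} J. Baik, E. Rains, The asymptotics of monotone subsequences of involutions, Duke Math. J. 109 (2001).
\bibitem{Bor} A. Borodin, Longest increasing subsequences of random colored permutations, Electron. J. Combin. 6 (1999).
\bibitem{CV} V. Chari, R. Venkatesh, Demazure modules, fusion products and $Q$-systems, Comm. Math. Phys. 333 (2015).
\bibitem{CGK} S. Corteel, A. Gitlin, D. Keating, Colored vertex models and $k$-tilings of the Aztec diamond, arXiv:2202.06020.
\bibitem{CGKM} S. Corteel, A. Gitlin, D. Keating, J. Meza, A vertex model for LLT polynomials, arXiv:2012.02376.
\bibitem{DOV} D. Dauvergne, J. Ortmann, B. Vir\'ag, The directed landscape, Acta Math. 229 (2022).
\bibitem{DV} D. Dauvergne, B. Vir\'ag, The scaling limit of the longest increasing subsequence, arXiv:2104.08210.
\bibitem{DK} P. Di Francesco, R. Kedem, Difference equations for graded characters from quantum cluster algebra, Transform. Groups 23 (2018).
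\bibitem{DZ} P. Di Francesco, P. Zinn-Justin, Quantum Knizhnik--Zamolodchikov equation, generalized Razumov--Stroganov sum rules and extended Joseph polynomials, J. Phys. A 38 (2005).
\bibitem{Ges} I. Gessel, Symmetric functions and P-recursiveness, J. Combin. Theory Ser. A 53 (1990).
\bibitem{GP} O. Gleizer, A. Postnikov, Littlewood--Richardson coefficients via Yang--Baxter equation, Int. Math. Res. Not. (2000).
\bibitem{GH} I. Grojnowski, M. Haiman, Affine Hecke algebras and positivity of LLT and Macdonald polynomials, preprint (2007).
\bibitem{IMS} T. Imamura, M. Mucciconi, T. Sasamoto, Skew RSK dynamics: Greene invariants, affine crystals and applications to $q$-Whittaker polynomials, Forum Math. Pi 11 (2023).
\bibitem{Kan} Y. Kanakubo, Polyhedral realizations for $B(\infty)$ and extended Young diagrams, Young walls of type $A^{(1)}_{n-1}$, $C^{(1)}_{n-1}$, $A^{(2)}_{2n-2}$, $D^{(2)}_n$, arXiv:2110.14140.
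\bibitem{Kas} M. Kashiwara, The crystal base and Littelmann's refined Demazure character formula, Duke Math. J. 71 (1993).
\bibitem{KMS} M. Kashiwara, T. Miwa, E. Stern, Decomposition of $q$-deformed Fock spaces, Selecta Math. 1 (1995).
\bibitem{Kea} D. Keating, Equivalences of LLT polynomials via lattice paths, arXiv preprint (2021).
\bibitem{KN} D. Keating, M. Nicoletti, Shuffling algorithm for coupled tilings of the Aztec diamond, arXiv:2303.09089.
\bibitem{Lam} T. Lam, Ribbon tableaux and the Heisenberg algebra, Math. Z. 250 (2005).
\bibitem{LLT} A. Lascoux, B. Leclerc, J.-Y. Thibon, Ribbon tableaux, Hall--Littlewood functions, quantum affine algebras, and unipotent varieties, J. Math. Phys. 38 (1997).
\bibitem{LT} B. Leclerc, J.-Y. Thibon, Littlewood--Richardson coefficients and Kazhdan--Lusztig polynomials, Adv. Stud. Pure Math. 28 (2000).
\bibitem{vL} M. van Leeuwen, Spin-preserving Knuth correspondences for ribbon tableaux, Electron. J. Combin. 12 (2005).
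\bibitem{Lit} P. Littelmann, Cones, crystals, and patterns, Transform. Groups 3 (1998).
\bibitem{NZ} T. Nakashima, A. Zelevinsky, Polyhedral realizations of crystal bases for quantized Kac--Moody algebras, Adv. Math. 131 (1997).
\bibitem{Sep} T. Sepp\"al\"ainen, Large deviations for increasing sequences on the plane, Probab. Theory Related Fields 112 (1998).
\bibitem{Shi} M. Shimozono, Affine type $A$ crystal structure on tensor products of rectangles, Demazure characters, and nilpotent varieties, J. Algebraic Combin. 15 (2002).
\bibitem{SW1} M. Shimozono, D. White, A color-to-spin domino Schensted algorithm, Electron. J. Combin. 8 (2001).
\bibitem{SW2} M. Shimozono, D. White, Color-to-spin ribbon Schensted algorithms, Discrete Math. 246 (2002).
\bibitem{SZ} M. Shimozono, M. Zabrocki, Hall--Littlewood vertex operators and generalized Kostka polynomials, Adv. Math. 158 (2001).
\end{thebibliography}

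\end{document}
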